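\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\F{\mathbb F}
\def\B{\mathcal B}
\def\G{\mathcal G}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fk{\mathfrak k}
\def\fl{\mathfrak l}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sym}{\operatorname{sym}}

\begin{document}

\title[]{On periodic profinite Moufang loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every periodic profinite Moufang loop is locally finite. It follows that the restricted Burnside problem for Moufang loops has a positive solution for every exponent: given $m$ and $n$, there are only finitely many finite Moufang loops of exponent $n$ with $m$ generators. The proof rests on a finiteness theorem, valid in every prime characteristic, for a graded algebra which comes from the dimension filtration.
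\end{abstract}

\maketitle

\section{Introduction}

The dimension filtration brings the methods of Lie theory to the study of discrete loops. Mostovoy, P\'erez-Izquierdo and Shestakov \cite{MPS} showed that it separates the elements of a free loop, as it does in a free group, and that its length bounds the nilpotency class of the left multiplication group. For groups, the deepest applications of such filtrations are two theorems of Zelmanov: the solution of the restricted Burnside problem \cite{Z1,Z2} and the local finiteness of periodic compact groups \cite{Z3}. Whether these survive without associativity is a natural test for non-associative Lie theory, and Moufang loops are the first class to consider.

The restricted Burnside problem for Moufang loops was solved by Grishkov \cite{Gr1} for prime exponents other than 3, by Nagy \cite{Nagy} for exponent 3, and by Grishkov, Sabinina and Zelmanov \cite{GSZ} for the exponents $p^k$ with $p>3$. The restriction on $p$ comes from the method, which uses the structure theory of Malcev algebras. In characteristics 2 and 3 the infinitesimal associator is not determined by the commutator, and this theory does not apply. Composite exponents present a further difficulty. The exponent of a loop gives no evident bound for the exponent of its multiplication group, so the reduction of Hall and Higman \cite{HH} cannot be quoted.

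Here we extend both of Zelmanov's theorems to Moufang loops, with no restriction on the primes. Our main result, Theorem~\ref{main}, states that \emph{every periodic profinite Moufang loop is locally finite}. No bound on the orders of the elements is assumed. Applied to a Cartesian product of finite loops, it shows that \emph{the restricted Burnside problem for Moufang loops has a positive solution for every exponent} (Corollary~\ref{rbp}). The proof uses Zelmanov's theorems and the classification of finite simple groups, and gives no explicit bounds.

As in \cite{Gr1,GSZ}, we pass to a group with triality and to its dimension filtration, but we keep the commutator and the associator as two independent operations. The main new tool is a bimodule of ``multiplications by a generic element''. With its help we show that a just infinite quotient of the multiplication algebra either is governed by finitely many Lie algebras, or is finite-dimensional over its extended centroid. This replaces the classification of prime Malcev algebras. The reduction to the case of one prime, in the last section, exploits the fact that triality forbids regular orbits of the symmetric group $S_3$.

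\section{Preliminaries}

\subsection{Moufang loops and groups with triality}
A loop is \emph{Moufang} if it satisfies $(xy)(zx)=(x(yz))x$. Any two elements of such a loop generate a group, so the order of an element is well defined. A loop is \emph{periodic} if all its elements have finite order, and \emph{profinite} if it is an inverse limit of finite loops.

Let $S=\langle\sigma,\rho\mid\sigma^2=\rho^3=(\sigma\rho)^2=1\rangle$. If $S$ acts on a group $G$, write $\hat g=g^{-1}g^\sigma$. Then $G$ is a \emph{group with triality} if
\begin{equation}\label{tri}
\hat g\,\hat g^{\rho}\,\hat g^{\rho^2}=1\qquad\text{for all }g\in G.
\end{equation}
In this case $M(G)=\{\hat g\mid g\in G\}$ is a Moufang loop with the product $x\cdot y=x^{-\rho}yx^{-\rho^2}$. Put $\Gamma=G\rtimes S$, let $\pi\colon\Gamma\to S$ be the projection, and let $D$ be the conjugacy class of $\sigma$ in $\Gamma$. The following facts are standard; see \cite{Doro,GZ,Hall}.

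\begin{enumerate}[(T1)]
\item For $x\in M(G)$ the elements $x,x^\rho,x^{\rho^2}$ commute, and $x^\sigma=x^{-1}$. The powers of $x$ in $M(G)$ and in $G$ coincide.
\item The fibres of $\pi$ on $D$ are $\sigma M(G)$ and its two conjugates under $\langle\rho\rangle$. If $d,e\in D$ and $\pi(d)=\pi(e)$, then $de$ is conjugate to an element of $M(G)$. If $\pi(d)\ne\pi(e)$, then $\langle d,e\rangle$ is conjugate to $S$; we call such subgroups \emph{standard}.
\item For $x\in M(G)$, conjugation by $x^\rho$ and by $x^{\rho^2}$ acts on $\sigma M(G)\cong M(G)$ as the right and the left multiplication by $x^{-1}$, respectively. If $F$ is a subloop, the union of the $\langle\rho\rangle$-conjugates of $\sigma F$ is closed under conjugation by its own elements.
\item Every finite Moufang loop is of the form $M(G)$ with $G$ finite. One can choose $G$ functorially with respect to surjections, and in such a way that $\Gamma$ is generated by $\sigma,\sigma\rho,\sigma x_1,\dots,\sigma x_k$ whenever $x_1,\dots,x_k$ generate the loop.
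\end{enumerate}

We shall also use Dietzmann's lemma: a group generated by a conjugation-invariant set of $k$ involutions is finite, of order bounded in terms of $k$. For profinite groups, generation is always understood in the topological sense.

\subsection{Zelmanov's theorems}
We need the following two results.

\begin{thm}[\cite{Z3}, building on \cite{Wilson}]\label{Zgroups}
A periodic compact group is locally finite. In particular, a finitely generated periodic profinite group is finite.
\end{thm}

\begin{thm}[\cite{Z4}, Theorem 1.1]\label{Zlie}
Let $\fg$ be a Lie algebra which satisfies a polynomial identity and is generated by a finite set. If all the generators and all their iterated commutators are ad-nilpotent, then $\fg$ is nilpotent.
\end{thm}

Below, graded algebras are algebras over $\F_p$ graded by positive integers, and $R^1$ is the associative algebra $R$ with a unit adjoined. We shall often use this consequence of the Poincar\'e--Birkhoff--Witt theorem:
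\begin{enumerate}[(PBW)]
\item an associative algebra generated by a finite-dimensional Lie subalgebra which is spanned by nilpotent elements is finite-dimensional.
\end{enumerate}
Write $\sym(w_1,\dots,w_N)=\sum_{\tau\in S_N}w_{\tau(1)}\cdots w_{\tau(N)}$. If $N$ is a power of $p$, linearizing the identity $\ad(w)^N=\ad(w^N)$ gives
\begin{equation}\label{adsym}
\sym(\ad w_1,\dots,\ad w_N)=\ad\sym(w_1,\dots,w_N).
\end{equation}

\begin{lem}\label{lie}
Let $\fg$ be a finitely generated graded Lie algebra.
\begin{enumerate}[\rm(a)]
\item If $\fg$ is spanned by homogeneous ad-nilpotent elements, then every graded ideal $\fh$ of finite codimension is a finitely generated Lie algebra.
\item Suppose that all homogeneous elements of $\fg$ are ad-nilpotent and that, for some $N$ and $k$, we have $\sym(\ad w_1,\dots,\ad w_N)=0$ for all $w_i\in\fg_{\ge k}$. Then $\fg$ is finite-dimensional.
\end{enumerate}
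\end{lem}
\begin{proof}
(a) As an ideal, $\fh$ is generated by finitely many of its homogeneous components. Thus $\fh/[\fh,\fh]$ is a finitely generated $\fg/\fh$-module, and it is finite-dimensional by (PBW). Since the grading is positive, $\fh$ is finitely generated.

(b) Substituting for the $w_i$ commutators of length $k$ in distinct variables, we get a polynomial identity of $\fg$. Now apply Theorem~\ref{Zlie}.
\end{proof}

\section{Algebras with a commutator and an associator}

Let $A$ be a vector space with an alternating bilinear product $ab$ and an alternating trilinear product $(a,b,c)$. Define operators on $A$ by
$$t(a)z=az,\qquad\delta(a,b)z=(a,b,z).$$
We call $A$ an \emph{M-algebra} if
\begin{gather}
[t(a),t(b)]=t(ab)-6\,\delta(a,b),\label{i1}\\
[\delta(a,b),t(c)]=t((a,b,c))-2\,\delta(ab,c),\label{i2}\\
\delta(ab,c)+\delta(bc,a)+\delta(ca,b)=2\,t((a,b,c)),\label{i3}\\
[\delta(a,b),\delta(c,d)]=\delta(c',d)+\delta(c,d')+t((ab,c,d)),\label{i4}
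\end{gather}
where $z'=(a,b,z)-(ab)z$ in the last identity. Closely related structures appear in \cite{Gr2,EO}. When 6 is invertible, \eqref{i1} expresses the triple product through the binary one. This fails in characteristics 2 and 3, where any 3-Lie algebra in the sense of Filippov \cite{Fil} is an M-algebra with zero binary product.

\begin{thm}\label{alg}
Let $A$ be a graded M-algebra over $\F_p$ generated by $A_1$, and let $y_1,\dots,y_m$ be a basis of $A_1$. Assume that
\begin{enumerate}
\item[\rm(N)] $t(a)$ and $\delta(a,b)$ are nilpotent for all homogeneous $a,b$;
\item[\rm(E)] there are a power $N$ of $p$ and an integer $k$ such that
$$\sym(t(a_1),\dots,t(a_N))=0=\sym(\delta(y_j,a_1),\dots,\delta(y_j,a_N))$$
for all $j$ and all $a_1,\dots,a_N\in A_{\ge k}$.
\end{enumerate}
Then $A$ is finite-dimensional.
\end{thm}

The proof occupies the rest of this section. Until \S\ref{two} we assume that $p$ is odd or that $AA=0$.

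\subsection{The multiplication algebra}
By \eqref{i1}, \eqref{i2} and \eqref{i4}, the space $\fl=t(A)+\delta(A,A)$ is a Lie algebra. Let $U$ be the associative algebra that it generates, and put
$$I=A_{\ge2}=AA+(A,A,A).$$

Replace $(a,b,c)$ by $(d,z,a)$ in \eqref{i2} and apply both sides to $b$. Similarly, replace $(a,b,c,d)$ by $(d,z,a,b)$ in \eqref{i4} and apply both sides to $c$. Read as identities between operators acting on $z$, the results are
\begin{gather}
\delta(ab,d)=t(a)\delta(b,d)-t(b)\delta(a,d)-2\,\delta(a,b)t(d),\label{f1}\\
\delta((a,b,c),d)=\delta(a,b)\delta(c,d)+\delta(b,c)\delta(a,d)+\delta(c,a)\delta(b,d)+\kappa\,t(d),\label{f2}
\end{gather}
where $\kappa=\delta(b,c)t(a)+\delta(c,a)t(b)-t(c)\delta(a,b)$. Together with \eqref{i1} and \eqref{i2}, they show by induction on the degree that $U$ is generated by the $t(y_i)$ and the $\delta(y_i,y_j)$. Since $A=U^1A_1$, it is enough to prove that $U$ is finite-dimensional.

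Suppose that it is not. Graded ideals of finite codimension in $U$ are finitely generated. Hence, by Zorn's lemma, $U$ has an infinite-dimensional graded quotient $R$ in which every non-zero graded ideal has finite codimension. (This reduction is borrowed from \cite{Z4}.) The algebra $R$ is not nilpotent, so a product of two non-zero graded ideals is non-zero. Passing to leading terms, we see that $R$ is prime. We keep the notation $t(a)$, $\delta(a,b)$ and $\fl$ for the images in $R$.

\subsection{The case when $\delta(I,I)=0$ in $R$}
The space $\fk=t(I)+\delta(A,I)$ is an ideal of finite codimension in $\fl$. By (N) and (PBW), the ideal $\fk U^1$ has finite codimension in $U$. As $I=U^1(A_2+A_3)$, we get
\begin{equation}\label{Izero}
I=I_0+\fk I\qquad\text{with }\dim I_0<\infty.
\end{equation}

From now on we compute in $R$, where $\fk=t(I)+\sum_j\delta(y_j,I)$. For $b,c\in I$, $x\in A$ and $y=y_j$, the identities \eqref{i1}--\eqref{i4} become
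\begin{gather*}
t(cb)=[t(c),t(b)],\qquad t((x,c,b))=[\delta(x,c),t(b)],\qquad\delta(cb,y)=2\,t((y,c,b)),\\
[\delta(x,c),\delta(y,b)]=\delta\bigl(y,(x,c,b)-(xc)b\bigr)+t((xc,y,b)).
\end{gather*}
The space $\fk I$ is spanned by the elements $cb$ and $(x,c,b)$, so $t(\fk I)$ and $\delta(y,\fk I)$ lie in $[\fk,\fk]$. By \eqref{Izero}, $\fk/[\fk,\fk]$ is finite-dimensional, and $\fk$ is finitely generated. The same formulae show that
$$\fk_{-1}=0,\qquad\fk_0=t(I),\qquad\fk_j=\fk_{j-1}+\delta(y_j,I)\quad(1\le j\le m)$$
are ideals of $\fk=\fk_m$.

Suppose that $\fk_j$ is finitely generated. Each homogeneous element of $\fk_j/\fk_{j-1}$ is represented by a single operator $\delta(y_j,b)$, or $t(b)$ if $j=0$, with $b$ homogeneous. By (N), (E) and \eqref{adsym}, Lemma~\ref{lie}(b) applies, and $\fk_j/\fk_{j-1}$ is finite-dimensional. Then $\fk_{j-1}$ is finitely generated by Lemma~\ref{lie}(a). Descending from $j=m$ to $j=0$, we find that $\fk$, and hence $\fl$, is finite-dimensional. By (PBW) so is $R$, a contradiction.

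\subsection{The bimodule of generic multiplications}
We may now assume that $\delta(I,I)\ne0$ in $R$. The linear maps $\phi\colon A\to R$ form an $R$-bimodule, with $(r\phi r')(d)=r\phi(d)r'$. The operation $\phi\mapsto\phi\circ u$, for $u\in U$, commutes with this structure. Among these maps are $t$ and
$$\partial_c\colon d\mapsto\delta(c,d)\qquad(c\in A).$$
Let $\G$ be the span of all $t\circ u$ and $\partial_c\circ u$ with $c\in A$ and $u\in U^1$, and let $\B=R^1\G$. By \eqref{i1}, \eqref{i2} and \eqref{i4} we have $[\fl,\G]\subset\G$, so $\B$ is a bimodule. It is graded by the amount by which a map raises the degree, and has no negative components.

\begin{lem}\label{fg}
The left $R^1$-module $\B$ is finitely generated.
\end{lem}
\begin{proof}
Let $\B'$ be the sub-bimodule generated by $t$ and the $\partial_{y_j}$. By \eqref{f1} and \eqref{f2} it contains every $\partial_c$. Let $u$ be $t(a)$ or $\delta(a,b)$. Then \eqref{i1} and \eqref{i2} show that $t\circ u\in\B'$, while \eqref{f1} and \eqref{f2}, with $y_j$ as the second argument of $\delta$, show that $\partial_{y_j}\circ u\in\B'$. Hence $\B'\circ U\subset\B'$ and $\B'=\B$. It follows that $\B/R\B$ is a finitely generated right $R^1$-module.

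We claim that $\delta(I,I)$ annihilates this module. By \eqref{f1} and \eqref{f2},
\begin{equation}\label{deep}
\partial_c\circ u\in R\B\qquad\text{for all }c\in I,\ u\in U^1.
\end{equation}
Let $a,b\in I$. By \eqref{i3}, $2\,t((a,b,d))=\delta(ab,d)-\delta(a,bd)+\delta(b,ad)$. Since either $p$ is odd or $t=0$, this and \eqref{deep} give
\begin{equation}\label{deep2}
t\circ\delta(a,b)\circ u\in R\B\qquad\text{for all }u\in U^1.
\end{equation}
Now, with $e=ud$, we have by \eqref{i2} and \eqref{i4}
\begin{align*}
[\delta(a,b),t(e)]&=t((a,b,e))-2\,\delta(ab,e),\\
[\delta(c,e),\delta(a,b)]&=\delta\bigl((c,e,a)-(ce)a,\,b\bigr)+\delta\bigl(a,\,(c,e,b)-(ce)b\bigr)+t((a,b,ce)).
\end{align*}
As functions of $d$, all the terms on the right lie in $R\B$ by \eqref{deep} and \eqref{deep2}. Thus $\G\,\delta(a,b)\subset R\B$. Since $\B=\G+R\B$, the claim follows.

The annihilator of $\B/R\B$ is therefore a non-zero graded ideal of $R$, and has finite codimension. So $\B/R\B$ is finite-dimensional, and homogeneous representatives of its basis generate $\B$ on the left.
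\end{proof}

\subsection{The extended centroid}
Recall from \cite{Mart} that the prime ring $R$ is contained in an algebra $RC$ over a field $C$, the \emph{extended centroid}, with the following properties. If $J$ is a non-zero ideal of $R$, then every bimodule map $J\to R$ is the multiplication by an element of $C$, and no non-zero element of $RC$ is annihilated by $J$.

For $d\in A$ let $e_d\colon\B\to R$ be the evaluation map $\phi\mapsto\phi(d)$. It is a homomorphism of bimodules.

\begin{lem}\label{cent}
The maps $e_d\colon\B\to RC$ span a finite-dimensional space $\bar A$ over $C$.
\end{lem}
\begin{proof}
Call homogeneous elements $d_1,\dots,d_s$ \emph{independent} if the image of
$$(e_{d_1},\dots,e_{d_s})\colon\B\to R^{\oplus s}$$
contains $J^{\oplus s}$ for some non-zero graded ideal $J$. By Lemma~\ref{fg}, $\B$ is generated on the left by some number $r$ of homogeneous elements. The maps $e_{d_i}$ raise the degree, so for an independent family and all $n$ we have
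$$s\dim J_{\le n}\le\dim\B_{\le n}\le r\,(1+\dim R_{\le n}).$$
As $J$ has finite codimension and $R$ is infinite-dimensional, $s\le r$.

Take a maximal independent family, and let $\mathcal K=\bigcap_i\ker e_{d_i}$. For homogeneous $d$, the set $J'=e_d(\mathcal K)$ is a graded ideal, and the image of $(e_{d_1},\dots,e_{d_s},e_d)$ contains $(JJ')^{\oplus(s+1)}$. By maximality, $J'=0$. Hence $e_d$ induces a bimodule map $J^{\oplus s}\to R$, which is given by some $c_1,\dots,c_s\in C$. For $\phi\in\B$ and $x\in J$ we get
$$x\,e_d(\phi)=e_d(x\phi)=x\sum_ic_i\,e_{d_i}(\phi),$$
and so $e_d=\sum_ic_ie_{d_i}$.
\end{proof}

Since $t$ and the $\partial_c$ belong to $\B$, the elements $t(a)$ and $\delta(a,b)$ of $RC$ depend only on $e_a$ and $e_b$, and do so $C$-linearly. Thus $C\fl$ is finite-dimensional over $C$, and by (PBW) so is $RC$.

Because $e_{ud}(\phi)=e_d(\phi\circ u)$, the rule $u\,e_d=e_{ud}$ defines a $C$-linear action of $U$ on $\bar A$. The two products are alternating, so on $\bar A$, too, the operators $t(a)$ and $\delta(a,b)$ depend $C$-linearly on $e_a$ and $e_b$. Let $U$ act on the finite-dimensional $C$-space
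$$V=(C+RC)\oplus\bar A,$$
by left multiplication on the first summand. We shall show that this action is nilpotent, which is the desired contradiction since $R$ is not nilpotent. The argument is that of Engel's theorem; compare \cite{Kas}.

For a graded subalgebra $B\subset A$ put $\fl(B)=t(B)+\delta(B,B)$, and let $\bar B$ be the $C$-span of the $e_b$ with $b\in B$. Among the $B$ for which $\fl(B)$ generates a nilpotent algebra of operators on $V$, choose one with $\dim_C\bar B$ maximal. By the $C$-linearity just noted, we may enlarge $B$ so that it contains every homogeneous $d$ with $e_d\in\bar B$.

Suppose that $B\ne A$. Since $\fl(B)$ acts nilpotently on $\bar A$, there is a homogeneous $y\notin B$ with $By+(B,B,y)\subset B$. Then $B'=B+\F_py$ is a graded subalgebra, and
$$\fl(B')=\fl(B)+\delta(y,B)+\F_p\,t(y).$$
By \eqref{i2} and \eqref{i4}, $\delta(y,B)$ normalizes $\fl(B)$, and the set of the $\delta(y,b)$ with $b\in B$ homogeneous is closed under commutators modulo $\fl(B)$. On each quotient $\fl(B)^iV/\fl(B)^{i+1}V$ it therefore induces a set of nilpotent operators closed under commutators. Such a set generates a nilpotent algebra, by Jacobson's theorem \cite[Chapter II, \S2]{Jac}. Hence $\fl(B)+\delta(y,B)$ acts nilpotently on $V$. By \eqref{i1} and \eqref{i2} this space is normalized by the nilpotent operator $t(y)$, so $\fl(B')$ acts nilpotently as well. But $e_y\notin\bar B$, contrary to the choice of $B$. So $B=A$, and the theorem is proved when $p$ is odd or $AA=0$.

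\subsection{Characteristic two}\label{two}
Let $p=2$. By \eqref{i2}, each $\delta(a,b)$ is a derivation of the binary product, so $AA$ is an ideal of $A$. The quotient $A/AA$ satisfies the hypotheses of the theorem and has zero binary product. Hence it is finite-dimensional. By \eqref{i1}, the binary product makes $A$ a Lie algebra, which is finitely generated because $\dim A/AA<\infty$. It is finite-dimensional by (N), (E) and Lemma~\ref{lie}(b). This completes the proof of Theorem~\ref{alg}.

\section{Pro-$p$ groups with triality}

\begin{thm}\label{prop}
Let $G$ be a finitely generated pro-$p$ group with triality, generated by $M(G)\cup M(G)^\rho$. If the loop $M(G)$ is periodic, then $G$ is finite.
\end{thm}

Let $\omega$ be the augmentation ideal of the completed group algebra $\F_p[[G]]$, and let $\Lambda=\bigoplus_{i\ge1}\omega^i/\omega^{i+1}$. The dimension subgroups $G_i=G\cap(1+\omega^i)$ form a base of open neighbourhoods of the identity, and $g\mapsto g-1$ embeds $\bigoplus G_i/G_{i+1}$ into $\Lambda$ as a Lie subalgebra. Let $L$ be its subalgebra generated by $\Lambda_1=G_1/G_2$. Then $L$ generates $\Lambda$, and it is enough to prove that $\Lambda$ is finite-dimensional.

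Put $A=\{z^\sigma-z\mid z\in L\}$. Every element of $A_i$ is the class of some $\hat g$ with $g\in G_i$, and $L_1=A_1+A_1^\rho$. Write $z^{(i)}=z^{\rho^i}$. For $a\in A$ we have $a^\sigma=-a$ and, by \eqref{tri}, $a^{(0)}+a^{(1)}+a^{(2)}=0$. Define
$$T(a)=a^{(2)}-a^{(1)},\qquad\Delta(a,b)=[a^{(1)},b^{(2)}],$$
and fix a basis $y_1,\dots,y_m$ of $A_1$. The next lemma is proved by the usual linearization of group laws; compare \cite[\S4]{GSZ} and, for laws holding on a coset, \cite{WZ}.

\begin{lem}\label{laws}
The following holds in $\Lambda$.
\begin{enumerate}[\rm(a)]
\item $[a,a^{(1)}]=0$ and $[\Delta(a,b),a]=0$ for all $a,b\in A$.
\item The elements $a$, $T(a)$ and $\Delta(a,b)$ are nilpotent for all homogeneous $a,b\in A$.
\item For some power $N$ of $p$ and some $k$, we have
$$\sym(T(a_1),\dots,T(a_N))=0=\sym(\Delta(y_j,a_1),\dots,\Delta(y_j,a_N))$$
for all $j$ and all $a_i\in A_{\ge k}$.
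\end{enumerate}
\end{lem}
\begin{proof}
For $x,y\in M(G)$ let $\gamma(x,y)$ be the group commutator of $x^\rho$ and $y^{\rho^2}$. Let $F$ be the subloop generated by $x$ and $y$. It is a group, so by (T3) $\gamma(x,y)$ centralizes $\sigma F$. In particular, it commutes with $x$. The closure of $F$ is a periodic compact group, so $F$ is finite by Theorem~\ref{Zgroups}. By (T3) and Dietzmann's lemma, $\gamma(x,y)$ lies in a finite group, and thus has finite order.

Let $x=\hat g$ and $y=\hat h$, let $N$ be a power of $p$, and let $f(g,h)$ be one of the elements
$$xx^\rho-x^\rho x,\qquad\gamma(x,y)x-x\gamma(x,y),\qquad(x^{\rho^2}-x^\rho)^N,\qquad(\gamma(y,x)-1)^N$$
of the group algebra. The first two are always zero. The third is zero if $x^N=1$, and the fourth if $\gamma(y,x)^N=1$. Expand $f$ as a power series in the variables $X_s=g^s-1$ and $Y_s=h^s-1$, where $s\in S$. Every monomial has degree at least $q$ in the $X_s$ and at least $l$ in the $Y_s$, where
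$$(q,l)=(2,0),\quad(2,1),\quad(N,0),\quad(N,N)$$
respectively. The component $f_0$ of bidegree $(q,l)$ is, respectively,
$$[a,a^{(1)}],\qquad[\Delta(a,b),a],\qquad T(a)^N,\qquad\Delta(b,a)^N,$$
where $a$ and $b$ are the linear parts of $x$ and $y$. Thus, if $g\in G_i$, $h\in G_j$ and $f(g,h)=0$, then $f_0$ vanishes on the classes of $x$ and $y$ in $A_i$ and $A_j$. This gives (b), the statement about $a$ itself being clear from $(x-1)^N=0$. It also gives (a) for homogeneous $a$ and $b$.

Now fix $h\in G_j$ and suppose that $f(g,h)=0$ for all $g$ in a coset $g_0G_k$. Take $g_\nu\in G_{k_\nu}$ with $k_\nu\ge k$, for $\nu=1,\dots,q$. Substitute $g=g_0g_1\cdots g_q$, and form the alternating sum over all the ways of omitting some of $g_1,\dots,g_q$. Only the monomials which involve each of $g_1,\dots,g_q$ survive. They lie in $\omega^n$, where $n=k_1+\dots+k_q+lj$. Modulo $\omega^{n+1}$ there remain only those which do not involve $g_0$, are linear in each $g_\nu$, and have degree $l$ in $h$. Their sum is the full linearization of $f_0$ with respect to $a$. This linearization therefore vanishes on $A_{\ge k}$.

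For the first two choices of $f$ we may take $k=1$, which completes the proof of (a). For (c), choose $h_j\in G$ so that $\hat h_j$ represents $y_j$. As $N$ runs over the powers of $p$, the closed sets
$$\{g\in G\mid\hat g^N=1\text{ and }\gamma(\hat h_j,\hat g)^N=1\text{ for all }j\}$$
cover $G$. By Baire's theorem one of them contains a coset $g_0G_k$, and (c) follows.
\end{proof}

Linearizing the first identity in (a), we get $[a^{(0)},b^{(1)}]=[a^{(1)},b^{(0)}]$. Therefore, with $\Delta=\Delta(a,b)$ and $\{i,j,k\}=\{0,1,2\}$,
\begin{equation}\label{br}
[a^{(i)},b^{(j)}]=\Delta^{(k)},\qquad[a^{(i)},b^{(i)}]=-\Delta^{(j)}-\Delta^{(k)}.
\end{equation}
As $\sigma$ sends $a^{(1)}$ to $-a^{(2)}$, it fixes $T(a)$ and $\Delta(a,b)$. So we can define two products on $A$ by
$$ab=[T(a),b]=\Delta^{(1)}-\Delta^{(2)},\qquad(a,b,c)=[\Delta(a,b),c].$$
Both are alternating by Lemma~\ref{laws}(a).

\begin{lem}\label{malg}
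With these products, $A$ is an M-algebra generated by $A_1$. Moreover, $L=A+A^\rho+\Delta(A,A)$.
\end{lem}
\begin{proof}
The operators $t(a)$ and $\delta(a,b)$ are the restrictions of $\ad T(a)$ and $\ad\Delta(a,b)$ to $A$. It is thus enough to verify \eqref{i1}--\eqref{i4} in $L$, with $T$ and $\Delta$ in place of $t$ and $\delta$. Put $e=ab$ and $u=(a,b,c)$. From $e=\Delta^{(1)}-\Delta^{(2)}$ we get
\begin{equation}\label{De}
\Delta=\Delta^{(1)}+e^{(2)}=\Delta^{(2)}-e^{(1)},\qquad T(e)=2\Delta-\Delta^{(1)}-\Delta^{(2)}.
\end{equation}
By \eqref{br}, $[T(a),T(b)]=-4\Delta-\Delta^{(1)}-\Delta^{(2)}$, and this is \eqref{i1}. Since $[\Delta^{(i)},c^{(i)}]=u^{(i)}$, \eqref{De} gives
\begin{equation}\label{Dc}
[\Delta,c^{(1)}]=u^{(1)}+\Delta(e,c),\qquad[\Delta,c^{(2)}]=u^{(2)}-\Delta(e,c).
\end{equation}
The difference of these equalities is \eqref{i2}. By \eqref{br} and \eqref{Dc}, the three terms of the Jacobi identity for $a^{(1)},b^{(1)},c^{(2)}$ are
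$$\Delta(ab,c)-2u^{(2)},\qquad\Delta(bc,a)+u^{(1)},\qquad\Delta(ca,b)+u^{(1)},$$
which proves \eqref{i3}. Finally, with $v=(a,b,d)$, two applications of \eqref{Dc} give
\begin{align*}
[\Delta,[c^{(1)},d^{(2)}]]&=[u^{(1)}+\Delta(e,c),\,d^{(2)}]+[c^{(1)},\,v^{(2)}-\Delta(e,d)]\\
&=\Delta(u-ec,d)+\Delta(c,v-ed)+(e,c,d)^{(2)}-(e,c,d)^{(1)},
\end{align*}
and this is \eqref{i4}.

Let $A'$ be the subalgebra of $A$ generated by $A_1$. By \eqref{br}--\eqref{Dc}, the space $A'+(A')^\rho+\Delta(A',A')$ is invariant under $\ad L_1$. It contains $L_1$, so it equals $L$. Applying $\sigma-1$ to it, we find that $A=A'$.
\end{proof}

Theorem~\ref{prop} now follows. By Lemma~\ref{laws} and \eqref{adsym}, the M-algebra $A$ satisfies (N) and (E), so it is finite-dimensional by Theorem~\ref{alg}. By Lemmas~\ref{malg} and~\ref{laws}(b), $L$ is finite-dimensional and is spanned by nilpotent elements of $\Lambda$. Hence $\Lambda$ is finite-dimensional by (PBW).

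\section{Local finiteness}

\begin{thm}\label{main}
Every periodic profinite Moufang loop is locally finite.
\end{thm}

\begin{cor}\label{rbp}
For any positive integers $m$ and $n$ there are only finitely many finite Moufang loops with $m$ generators which satisfy $x^n=1$.
\end{cor}

Indeed, choose $m$ generators in each of these loops. The Cartesian product of the loops is periodic and profinite. Its subloop generated by the $m$ resulting elements is finite by Theorem~\ref{main}, and maps onto every factor. In particular, residually finite Moufang loops of finite exponent are locally finite, and the locally finite Moufang loops satisfying $x^n=1$ form a variety.

\medskip

To prove the theorem, consider the closure of a finitely generated subloop. By (T4) and passage to the inverse limit, it is of the form $M(G)$, where the profinite group $\Gamma=G\rtimes S$ is generated by a finite number $m$ of elements of $D$. By (T2),
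\begin{equation}\label{per}
de\text{ has finite order whenever }d,e\in D\text{ and }\pi(d)=\pi(e).
\end{equation}
We have to show that $D$ is finite.

By a \emph{chief factor} we mean a quotient $H/H'$, where $H'<H\le G$ are open normal subgroups of $\Gamma$ with no normal subgroup strictly between them. The main step is to find one open subgroup which centralizes all the chief factors. Recall that $\Gamma$, being finitely generated, has only finitely many open subgroups of any given index.

\subsection{Actions with small orbits}
Call a continuous action of $\Gamma$ on a discrete set \emph{small} if all the orbits of $S$, and hence of every standard subgroup, have length 1 or 3.

\begin{lem}\label{small}
There is an open normal subgroup of $\Gamma$ which acts trivially in every small action.
\end{lem}
\begin{proof}
Let $\Omega$ be the disjoint union of all non-trivial transitive small actions, taken up to isomorphism. For $x\in\Omega$ define $\varphi_x\colon D\to\F_2$ by setting $\varphi_x(d)=1$ if and only if $d$ moves $x$. The values of $\varphi_x$ on the three involutions of a standard subgroup add up to zero. For $d\in D$ let $\lambda_d$ be the indicator function of $\{e\in D\mid\pi(e)\ne\pi(d)\}$. Then
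\begin{equation}\label{phi}
\varphi_{x^d}=\varphi_x+\varphi_x(d)\lambda_d.
\end{equation}
Indeed, $\varphi_{x^d}(e)=\varphi_x(e^d)$, so \eqref{phi} holds at $e$ when $\pi(e)\ne\pi(d)$. Any other $e$ lies in a standard subgroup with two involutions of the former kind, so \eqref{phi} holds there too.

There are three functions $\lambda_d$, and their sum is zero. Thus the $\Gamma$-orbit of $\varphi_x$ has at most four elements. By \eqref{phi}, $\varphi_x$ is determined by its stabilizer, so only finitely many functions $\varphi_x$ occur. Fix one orbit $\varphi_1,\dots,\varphi_k$ of them and put $\Omega_i=\{x\mid\varphi_x=\varphi_i\}$. It suffices to show that $\Gamma$ acts on $\Omega_1\cup\dots\cup\Omega_k$ through a finite group.

By \eqref{phi}, $k$ is 3 or 4, and each $d\in D$ exchanges two of the $\Omega_i$ and fixes the others pointwise. The pair exchanged by $d$ determines $\lambda_d$, and hence $\pi(d)$. For $i\ne j$ let $B_{ij}$ be the set of bijections $\Omega_i\to\Omega_j$ induced by elements of $D$. It is non-empty, and $B_{ji}=B_{ij}^{-1}$. Let $i,j,l$ be distinct. If $d$ induces an element of $B_{ij}$ and $e$ an element of $B_{jl}$, then $d^e$ induces their composition. Hence $B_{ij}B_{jl}=B_{il}$. It follows that
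$$B_{ij}B_{ji}B_{ij}=B_{ij}B_{jl}B_{li}B_{ij}=B_{il}B_{lj}=B_{ij}.$$
By induction on the length, any product of elements of $D$ which maps $\Omega_i$ to $\Omega_j$, with $i\ne j$, induces an element of $B_{ij}$. The same is true for any such element of $\Gamma$, because $D$ is compact.

Consequently, an element of $\Gamma$ which preserves $\Omega_i$ acts on it as some $de$ with $\pi(d)=\pi(e)$. For every $g\in\Gamma$ the element $g^{12}$ preserves all the $\Omega_i$, so by \eqref{per} $g$ acts with finite order. The quotient of $\Gamma$ by the kernel of the action is thus periodic, and it is finite by Theorem~\ref{Zgroups}.
\end{proof}

Small actions arise from direct decompositions.

\begin{lem}\label{blocks}
Let $X=X_1\times\dots\times X_k$ be a group with triality, in which $S$ permutes the non-trivial subgroups $X_i$.
\begin{enumerate}[\rm(a)]
\item No orbit of $S$ on the set of factors has length 6.
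\item If $X_i$ lies in an orbit of length 2, then $gg^\rho g^{\rho^2}=1$ for all $g\in X_i$.
\item Suppose that $k>1$, that there are no orbits of length 2, and that the action of $S$ extends to a continuous action of $\Gamma$ which permutes the factors transitively. Then the action of $\Gamma$ on $X_1\cup\dots\cup X_k$ is small.
\end{enumerate}
\end{lem}
\begin{proof}
For (a) and (b), take the $X_i$-component of \eqref{tri} with $g\in X_i$. In the same way, if $X_i$ lies in an orbit of length 3 of a standard subgroup, then the involution of that subgroup which preserves $X_i$ centralizes it.

For (c) it is enough to show that every $d\in D$ preserving $X_i$ centralizes it. Some $e\in D$ moves $X_i$. We may assume that $\pi(e)\ne\pi(d)$, since otherwise we can replace $e$ by one of the other two involutions of a standard subgroup containing it. Then $X_i$ lies in an orbit of length 3 of $\langle d,e\rangle$, and the previous remark applies.
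\end{proof}

\subsection{Non-abelian chief factors}

\begin{lem}\label{nonab}
There is an open normal subgroup $K_0$ of $\Gamma$, contained in $G$, which centralizes all the non-abelian chief factors. In particular, $K_0$ is prosoluble.
\end{lem}
\begin{proof}
Let $X$ be such a factor. Suppose first that it is a product of several simple groups. By Kegel's theorem \cite{Kegel}, a finite group with an automorphism $\rho$ such that $\rho^3=1$ and $gg^\rho g^{\rho^2}=1$ identically is nilpotent. So Lemma~\ref{blocks}(b) excludes orbits of length 2, and $X$ is centralized by the subgroup of Lemma~\ref{small}.

Now let $X$ be simple. The element $\sigma$ acts on it non-trivially, because $D$ generates $\Gamma$. Then $M(X)$ is a simple loop \cite{Doro}, and Dietzmann's lemma bounds $|X|$ in terms of $|M(X)|$. By Liebeck's theorem \cite{Liebeck}, a finite simple Moufang loop is a group or a Paige loop over some field $\F_q$. In the latter case it contains $\mathrm{PSL}_2(q)$. By the classification of finite simple groups, $|X|$ is therefore bounded in terms of the largest order of an element of $M(X)$.

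Suppose that there are infinitely many pairwise non-isomorphic simple chief factors $X_1,X_2,\dots$, and let $C_i=C_G(X_i)$. Outer automorphism groups of finite simple groups are soluble, so the socle $X_i$ is the only non-abelian composition factor of $G/C_i$. Hence any finite intersection of the $C_j$ with $j\ne i$ has non-trivial image in $G/C_i$, and this image contains $X_i$. By compactness, the image of $G$ in $\prod G/C_i$ contains $\prod X_i$. But then $\prod M(X_i)$ is periodic, although the orders of the elements of the $M(X_i)$ are unbounded. This is impossible. So the simple chief factors have bounded order, and there are only finitely many distinct centralizers of such factors.
\end{proof}

\subsection{Abelian chief factors}

\begin{lem}\label{ab}
There is an open normal subgroup of $\Gamma$ which centralizes all the abelian chief factors.
\end{lem}
\begin{proof}
Let $X$ be a chief factor of exponent $p$. Then $X\otimes\overline{\F}_p$ is a direct sum of irreducible $\Gamma$-modules, each of which satisfies \eqref{tri}. Let $W$ be one of them, and denote by bars the images in $\mathrm{GL}(W)$. We shall show that either the subgroup of Lemma~\ref{small} acts trivially on $W$, or $|\bar\Gamma|$ is bounded in terms of $m$ and $|\Gamma:K_0|$. This suffices.

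\smallskip
\emph{Step 1. If $E\le\bar G$ is an $S$-invariant abelian $p'$-group, then the orbits of $S$ on the weights of $E$ in $W$ have length 1 or 3.}

Length 6 is excluded by Lemma~\ref{blocks}(a). Suppose that a weight $\chi$ is fixed by $\rho$ and moved by $\sigma$. Then $\Xi=\{\chi(\hat a)\mid a\in E\}$ is a non-trivial group of roots of unity. For $a\in E$, the involutions $\sigma^a$ and $\sigma\rho$ generate the image of a standard subgroup. Their product $\hat a\rho$ acts on the weight space $W_\chi$ as $\chi(\hat a)\rho$. Let $\mu$ be an eigenvalue of $\rho$ on $W_\chi$. By Lemma~\ref{blocks}(b), applied to these subgroups, every element of $\Xi\mu$ is a root of $z^2+z+1$. So $\Xi=\{1,-1\}$, and the two roots add up to zero, which is false.

\smallskip
Since $W$ is irreducible, normal nilpotent subgroups of $\bar\Gamma$ are $p'$-groups. If $\bar G$ contains a non-scalar abelian subgroup which is normal in $\bar\Gamma$, then $\Gamma$ permutes its weight spaces transitively. By Step~1 and Lemma~\ref{blocks}(c), the subgroup of Lemma~\ref{small} acts trivially on $W$.

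So assume that all such subgroups are scalar. Let $Z$ be the cyclic group of scalars in $\bar G$, and $F$ the Fitting subgroup of $\bar G$. Then every characteristic abelian subgroup of $F$ lies in $Z$. As is well known, this implies that $F/Z$ is a direct product of elementary abelian groups $V_r$, one for each prime $r$, on which the commutator induces non-degenerate alternating forms.

\smallskip
\emph{Step 2. The space $Y=[V_r,\sigma]$ is zero for $r\ge5$, and has dimension at most 3 for $r=2,3$.}

Let $V_0\subset V_r$ be an $S$-invariant totally isotropic subspace. Its preimage $E$ in $F$ is abelian. The characters of $E$ extending the scalar character of $Z$ are permuted transitively by $F$, so all $|V_0|$ of them are weights. By Step~1, each is fixed by one of the three involutions of $S$. Hence $\sigma$ fixes at least a third of them. Those fixed by $\sigma$ form a coset of the annihilator of $[V_0,\sigma]$, and therefore
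$$|[V_0,\sigma]|\le3.$$
For $x\in Y$, the span of $x$ and $x^\rho$ is $S$-invariant, and it is totally isotropic by (T1). Also, $x=x^{\rho\sigma}-x^\rho$. Taking this span for $V_0$, we see that $Y=0$ if $r\ge5$. If $\dim Y\ge4$, choose $x\ne0$ in $Y$, and then $y\in Y$ orthogonal to $x$ and $x^\rho$ and not proportional to $x$. The span $V_0$ of $x,x^\rho,y,y^\rho$ is totally isotropic, and $[V_0,\sigma]$ contains $x$ and $y$. This is a contradiction.

\smallskip
Since $\Gamma$ is generated by $m$ conjugates of $\sigma$, its fixed points in $F/Z$ form a subgroup of index at most $6^{3m}$. By taking commutators, this subgroup embeds into $\mathrm{Hom}(\bar\Gamma,Z)$, which has order at most 2. Hence $|F/Z|\le2\cdot6^{3m}$.

The group $H=\bar K_0F$ is soluble and has Fitting subgroup $F$, so $C_H(F)=Z$. Thus $H/Z$ embeds into the group of automorphisms of $F$ which are trivial on $Z$. Those among them which are trivial on $F/Z$ form the group $\mathrm{Hom}(F/Z,Z)$, of order at most $|F/Z|$. So $|H:Z|$ is bounded in terms of $m$. It follows that $|\bar\Gamma:Z|$, and with it $|\bar D|$, is bounded in terms of $m$ and $|\Gamma:K_0|$. By Dietzmann's lemma, so is $|\bar\Gamma|$.
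\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}
By Lemmas~\ref{nonab} and~\ref{ab}, there is an open normal subgroup $K$ of $\Gamma$, contained in $G$, which centralizes every chief factor. Such a subgroup is pronilpotent, so it is the product of its Sylow subgroups $P_p$. These are finitely generated. The loop $M(K)=\prod M(P_p)$ is periodic, and therefore $M(P_p)$ is trivial for almost all $p$. For these primes $\sigma$, and hence $\Gamma$, centralizes $P_p$. We shall show that each $P=P_p$ is finite. Then the centre of $\Gamma$ is open and $D$ is finite, as required.

Let $Q$ be the closed subgroup generated by $M(P)\cup M(P)^\rho$. It is $S$-invariant and normal in $P$. Every $x\in M(P)$ is equal to $\hat g$ for $g=x^\rho$, so $M(Q)=M(P)$. Let $P^*$ be the normal closure of $Q$ in $\Gamma$.

If $H$ is a closed normal subgroup of $P$ and $d\in D$, then $HH^d/H$ is periodic. Indeed, for $g\in H$ the element $g^d$ is congruent modulo $H$ to $g^{-1}g^d=d^gd$, which has finite order by \eqref{per}. Now $Q$ is normalized by $K$, so it has finitely many conjugates. Starting with $H=Q$, we therefore reach $P^*$ after finitely many steps of the form $H\mapsto HH^d$. Hence $P^*/Q$ is periodic.

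Next, $\sigma$, and hence $\Gamma$, centralizes $P/P^*$. So the quotient of $\Gamma$ by $P^*\prod_{r\ne p}P_r$ has an open centre. The image of $D$ in it is finite, and the quotient is finite by Dietzmann's lemma. Thus $P/P^*$ is finite.

It follows that $P/Q$ is periodic, and so finite by Theorem~\ref{Zgroups}. Therefore $Q$ is a finitely generated pro-$p$ group, and it is finite by Theorem~\ref{prop}. Hence $P$ is finite, and Theorem~\ref{main} is proved.

\end{document}
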